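\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype,enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\GG}{\mathcal G}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\IRC}{\textup{(IRC)}}
\numberwithin{equation}{section}

\title[Projections and fibres under irreducible rotations]{Absolute continuity of projections and dimension conservation under irreducible rotations}
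\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\mu$ be a self-similar measure on $\R^d$, with arbitrary overlaps, whose rotations generate a dense subgroup of a connected semisimple group acting irreducibly. We prove that every projection of $\mu$ to a $k$-plane, $k<d$, has dimension $\min\{k,\dim\mu\}$ and is dimension conserving, and that it is equivalent to Lebesgue measure on its support if $\dim\mu>k$. When the group is $\SO(d)$, $d\ge3$, every projection is singular otherwise, also at $\dim\mu=k$. This removes the finite-energy and separation hypotheses from a theorem of Jin and Sahlsten, and replaces their density hypothesis by irreducibility. The same extension holds for sets. For an arbitrary connected rotation group we compute the dimension of every projection from the invariant subspaces and give a criterion for absolute continuity. An example shows that the set theorem is false in the plane.
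\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
By the theorem of Marstrand and Mattila, a Borel measure of dimension greater than $k$ has an absolutely continuous projection to almost every $k$-plane $V\in\Gr(d,k)$; see \cite{Mattila}. For a self-similar measure with enough rotations one hopes for the same conclusion on \emph{every} plane. The corresponding statement about dimension was proved for dense rotations by Hochman and Shmerkin \cite{HS} and by Falconer and Jin \cite{FJ}. For absolute continuity it fails in $\R^2$, by an example of Rapaport \cite{Ra17}.

Jin and Sahlsten \cite{JS} recently proved it for $d\ge3$. They assume that the rotations generate a dense subgroup of $\SO(d)$ and that the measure has finite $t$-energy for some $t>k$. To determine the dimension of the conditional measures on the fibres, they assume strong separation as well. From this they deduce a projection and slicing theorem for sets.

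We show that the energy and separation hypotheses are unnecessary, and that the rotation group may be far smaller than $\SO(d)$. The last point needs a new argument. If the group is small, the orbit of $V$ is a thin subset of $\Gr(d,k)$, and Marstrand's theorem gives no information on it. In its place we use self-similarity to prove an averaged estimate along the orbit.

\subsection{Main results}
Let $A\subset\R^d$ be the attractor of a finite iterated function system (IFS)
\[
 S_i(x)=r_iO_ix+a_i,\qquad 0<r_i<1,\quad O_i\in\mathrm O(d),\quad i\in\mathcal I,
\]
and let $\mu=\sum_ip_iS_i\mu$ be a self-similar measure with positive weights. No separation is assumed anywhere. Let $G$ be the closure of the group generated by the $O_i$, let $G^0$ be its identity component, and let $G'=[G^0,G^0]$. For an integer $1\le k<d$ we consider the
\begin{description}
\item[(IRC)] \textbf{Irreducible rotation condition.} $G^0$ acts irreducibly on $\R^d$, and either $G^0$ is semisimple or $k<d/2$.
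\end{description}
This holds for all $k$ if $G=\SO(d)$ and $d\ge3$. It also holds for all $k$ if $G$ is $\mathrm{SU}(n)$ acting on $\mathbb C^n$, $n\ge2$, or $\SO(3)$ in an irreducible representation of any dimension. For $k=1$ and $d\ge3$ it only asks that $G^0$ be irreducible.

We write $\pi_V$ for the orthogonal projection to $V$ and $\LL_V$ for Lebesgue measure on $V$.

\begin{theorem}\label{thm:sets}
Assume \IRC\ and $\dimH A>k$. Then $\inf_{V\in\Gr(d,k)}\LL_V(\pi_VA)>0$, and for every $V\in\Gr(d,k)$,
\[
 \dimH(A\cap\pi_V^{-1}\{y\})=\dimH A-k\quad\text{for $\LL_V$-almost every }y\in\pi_VA.
\]
\end{theorem}

This is a consequence of our theorem for measures. Put $\mu_V=\pi_V\mu$, let $\mu_{V,y}$ be the conditional measures of $\mu$ on the fibres $\pi_V^{-1}\{y\}$, and let $\Gamma^V_h$ be the centred Gaussian density on $V$ with covariance $h^2I$.

\begin{theorem}\label{thm:main}
Assume \IRC. The following hold for every $V\in\Gr(d,k)$.
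\begin{enumerate}[label=\textup{(\roman*)}]
\item The measure $\mu_V$ is exact dimensional of dimension $\min\{k,\dim\mu\}$. For $\mu_V$-almost every $y$, the measure $\mu_{V,y}$ is exact dimensional of dimension $\dim\mu-\dim\mu_V$.
\item If $\dim\mu>k$, then $\mu_V$ is equivalent to $\LL_V|_{\pi_VA}$. Its density $f_V$ satisfies
\begin{equation}\label{eq:rates}
 \|f_V-\Gamma^V_{2^{-j}}*\mu_V\|_1\le Ce^{-cj^{1/3}},\qquad
 \int_{\{f_V>M\}}f_V\dd\LL_V\le Ce^{-c(\log M)^{1/3}}
\end{equation}
for $j,M\ge1$, with $C,c>0$ independent of $V$.
\item If $\dim\mu<k$, then $\mu_V$ is singular. It is also singular if $\dim\mu=k$, provided that $k=1$ or that $G$ is transitive on the unit sphere.
\end{enumerate}
\end{theorem}

In the setting of \cite{JS} this settles the question of absolute continuity.

\begin{corollary}
Let $d\ge3$, $G=\SO(d)$ and $1\le k<d$. For every $V\in\Gr(d,k)$, the measure $\mu_V$ is absolutely continuous if $\dim\mu>k$ and singular if $\dim\mu\le k$. In both cases $\pi_V$ is dimension conserving.
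\end{corollary}

For reducible groups, the only obstructions come from invariant subspaces.

\begin{theorem}\label{thm:general}
Suppose that $G$ is connected, and let $V\in\Gr(d,k)$. Then $\mu_V$ is exact dimensional, and
\begin{equation}\label{eq:formula}
 \dim\mu_V=\min_U\bigl\{\dim\mu_U+k-\dim(U\cap V)\bigr\},
\end{equation}
where $U$ runs over the $G$-invariant subspaces of $\R^d$. Suppose also that $V$ contains no nonzero $G'$-invariant subspace, and that
\begin{equation}\label{eq:super}
 \dim\mu_U>\dim(U\cap V)\quad\text{for every $G$-invariant }U\ne\{0\}.
\end{equation}
Then $\mu_V$ is equivalent to $\LL_V|_{\pi_VA}$, the bounds \eqref{eq:rates} hold with constants depending on $V$, and $\mu_{V,y}$ is exact dimensional of dimension $\dim\mu-k$ for $\mu_V$-almost every $y$.
\end{theorem}

By \eqref{eq:formula}, a strict reverse inequality in \eqref{eq:super} for a single $U$ makes $\mu_V$ singular. The hypothesis involving $G'$ cannot be dropped either, even for sets. The next example gives a negative answer to the planar question in \cite[Section~10]{JS}.

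\begin{proposition}\label{prop:plane}
There are strongly separated self-similar sets in $\R^2$, with $G=\SO(2)$ and dimension arbitrarily close to $2$, whose projections have zero length in a dense $G_\delta$ set of directions.
\end{proposition}

\subsection{Previous work and proof strategy}\mbox{}

\smallskip\noindent\textit{Dimension.}
Algom and Shmerkin \cite{AS} weakened the density hypothesis of \cite{HS,FJ} to a condition on the orbit of $V$, using the restricted projection theorem of Gan, Guo and Wang \cite{GGW}. Their condition is sharp for lines and hyperplanes. Formula \eqref{eq:formula} covers all planes, and its proof does not use a restricted projection theorem.

\smallskip\noindent\textit{Absolute continuity and fibres.}
Besides \cite{JS}, the closest work is that of Algom, Rodriguez Hertz and Wang \cite{ARW1}. They allow small orbits, but need a spectral gap that is large in terms of a dimension of $\mu$ relative to the orbit. In return they obtain Sobolev regularity. In the plane, Jin and Sahlsten \cite{JS2} treat Diophantine rotations, again assuming finite energy and, for the conditional measures, strong separation. Shmerkin and Solomyak \cite{SS} showed that the $L^q$ dimensions of a self-similar measure tend to its dimension as $q\downarrow1$, and \cite{ARW2} uses this to avoid energy hypotheses for planar self-conformal measures. Our Lemma~\ref{lem:prune} is a variant of this fact for projections. At the critical dimension, Ero\u glu \cite{Er} and Farkas \cite{Fa} showed that dense rotations force the projections of a self-similar \emph{set} to be null. The planar example uses the Pisot resonance exploited in \cite{NPS,Ra17}.

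\smallskip\noindent\textit{Proof strategy.}
From \cite{JS} we take the use of $L^1$ differences of Gaussian smoothings, which were found independently in Littlewood--Paley form in \cite{ARW2}. We also take from \cite{JS} the passage from an average over directions to each direction through Varj\'u's theorem \cite{Va}. What is new is the estimate for the average.

Let $\phi(W)$ be the average dimension of the projections along the orbit of a subspace $W$. Suppose that $\phi$ increases whenever $W$ is enlarged. Then the cylinders lying over one small cube of $W$ are spread out in every direction of $W^\perp$. A small rotation $\exp X$ therefore shifts their projections by different amounts. At a frequency $\xi\in W$ for which $X\xi$ leaves $W$, this makes their contributions almost orthogonal, as in the transversality argument of Tsujii \cite{Ts}. The other frequencies lie near a proper subspace $W_1$ of $W$. By self-similarity they are controlled by the projections to $W_1$, and we use induction on the dimension. The same estimate first determines $\phi$ and then gives power decay on average.

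\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:entropy} defines $\phi$, and Section~\ref{sec:dim} proves the main estimate and \eqref{eq:formula}. Sections~\ref{sec:average} and~\ref{sec:mix} prove absolute continuity. Section~\ref{sec:fibres} treats equivalence and fibres, Section~\ref{sec:critical} the critical dimension, and Section~\ref{sec:sets} the results on sets. Section~\ref{sec:open} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Logarithms are to base $2$, balls are closed, and $T\nu$ is the image of a measure $\nu$ under a map $T$. Integrals over compact groups use the Haar probability measure. Positive constants $C,c$ may change from line to line. They never depend on the running scale or on the group element.

After a change of coordinates, $0\in A\subset B(0,1)$. For a word $w=i_1\cdots i_n$ put $S_w=S_{i_1}\circ\dots\circ S_{i_n}$, define $r_w,O_w,p_w$ as the corresponding products, and let $x_w=S_w(0)\in A$. The $O_w$ are dense in $G$, since a closed subsemigroup of a compact group is a group. For a set $\GG$ of words, $p(\GG)=\sum_{w\in\GG}p_w$.

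Let $r_*=\min_ir_i$. Let $\Lambda_r$ be the set of words with $r_w\le r$ that have no proper prefix with this property. For $0<r\le1$,
\[
 \mu=\sum_{w\in\Lambda_r}p_wS_w\mu,\qquad r_*r<r_w\le r\quad(w\in\Lambda_r).
\]
For a subspace $W$ and $g\in G$, put $\mu_{W,g}=\pi_Wg\mu$. Thus $\mu_W=\mu_{W,I}$. We often use the identity
\begin{equation}\label{eq:zoom}
 \pi_WgS_wx=\pi_Wgx_w+r_w\pi_WgO_wx .
\end{equation}
It shows that $\pi_WgS_w\mu$ is a copy of $\mu_{W,gO_w}$ scaled by $r_w$.

\subsection{Results used}
Every self-similar measure is exact dimensional \cite{FH}. Its dimension is then also its entropy dimension. For any probability measure on $\R^d$, the upper and lower local dimensions may be computed almost everywhere with dyadic cubes in place of balls.

The group $G'$ is compact, connected, semisimple and normal in $G$. Write $\|F\|_\Lip$ for the sum of the supremum norm and the Lipschitz constant of $F$.

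\begin{theorem}\label{thm:varju}
Let $N$ be a compact connected semisimple Lie group.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \cite[Corollary~2.5]{BG} Every dense subgroup of $N$ contains a finitely generated dense subgroup.
\item \cite[Corollary~7]{Va} Let $h_0$ be the identity and let $h_1,\dots,h_q$ generate a dense subgroup of $N$. There is $c>0$ such that every Lipschitz function $F$ on $N$ with mean zero and $\|F\|_2=1$ satisfies
\[
 \Bigl\|\frac1{q+1}\sum_{j=0}^qF(\,\cdot\,h_j)\Bigr\|_2\le1-\frac c{\log^2(2+\|F\|_\Lip)}.
\]
\end{enumerate}
\end{theorem}

\section{Entropy of projections and heavy cylinders}\label{sec:entropy}

\subsection{The average dimension along an orbit}
For $t\ge0$, let $H_t(W,g)$ be the Shannon entropy of $\mu_{W,g}$ for the partition of $\R^d$ into cubes of side $2^{-t}$. Moving each point by $O(2^{-t})$, or replacing the grid by one of comparable mesh, changes it by $O(1)$. The first lemma is a form of the local entropy averages argument of \cite{HS,FJ}.

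\begin{lemma}\label{lem:phi}
There is $C_0=C_0(d,r_*)$ such that, for every subspace $W$ and integer $L\ge1$,
\begin{equation}\label{eq:lea}
 \liminf_{t\to\infty}\ \inf_{g\in G}\frac{H_t(W,g)}t\ge\frac1L\Bigl(\int_GH_L(W,g)\dd g-C_0\Bigr).
\end{equation}
Hence $\phi(W)=\lim_{t\to\infty}t^{-1}\int_GH_t(W,g)\dd g$ exists and is lower semicontinuous in $W$, and the left side of \eqref{eq:lea} equals $\phi(W)$.
\end{lemma}

\begin{proof}
Put $\lambda_t=\sum_{w\in\Lambda_{2^{-t}}}p_w\delta_{O_w}$. Choose a continuous function $F$ on $G$ within $O(1)$ of $H_L(W,\cdot)$. Concavity of conditional entropy and \eqref{eq:zoom} give
\[
 H_{t+L}(W,g)-H_t(W,g)\ge\int F(gO)\dd\lambda_t(O)-C,\qquad C=C(d,r_*).
\]
For $t>0$ we have $\lambda_t=\sum_ip_i\delta_{O_i}*\lambda_{t+\log r_i}$. So any weak limit $\lambda$ of $T^{-1}\int_0^T\lambda_t\dd t$, as $T\to\infty$, satisfies $\lambda=\sum_ip_i\delta_{O_i}*\lambda$. By the maximum principle, $\lambda$ is Haar measure.

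Now integrate the displayed inequality over $0\le t\le T$. The left side gives at most $LH_T(W,g)+O(L^2)$. The right side, divided by $T$, tends to $\int F-C$, uniformly in $g$ by equicontinuity. This proves \eqref{eq:lea}.

Letting $L\to\infty$ shows that the limit exists and equals the left side. For fixed $L$, the integral in \eqref{eq:lea} changes by $O(1)$ when $W$ moves by $2^{-L}$. This gives semicontinuity.
\end{proof}

Clearly $\phi(\{0\})=0$ and
\begin{equation}\label{eq:lip}
 0\le\phi(W)-\phi(W_1)\le\dim W-\dim W_1\qquad(W_1\subset W).
\end{equation}
If $U$ is $G$-invariant, then $\mu_U$ is self-similar and $\mu_{U,g}=g\mu_U$. Therefore $\phi(U)=\dim\mu_U$.

\subsection{Removing heavy cylinders}
The next lemma replaces the energy hypothesis.

\begin{lemma}\label{lem:prune}
Let $\WW$ be a compact family of subspaces on which $\phi>\beta$. There are $C,c>0$ such that for every $g\in G$ and $0<r\le1$ there is $\GG\subset\Lambda_r$ with $p(\GG)\ge1-Cr^c$ and
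\begin{equation}\label{eq:prune}
 p\{w\in\GG:|\pi_Wgx_w-y|\le r\}\le Cr^\beta\qquad(W\in\WW,\ y\in W).
\end{equation}
\end{lemma}

We say that $\GG$, and also the measure $\mu'=\sum_{w\in\GG}p_wS_w\mu\le\mu$, is \emph{pruned for $(\WW,\beta)$ at $(g,r)$}. The measure $\pi_Wg\mu'$ gives mass $O(r^\beta)$ to every ball of radius $O(r)$.

\begin{proof}
We may assume $\beta>0$. By compactness, and since we may intersect finitely many sets $\GG$, it is enough to treat a neighbourhood of one $W_0\in\WW$. Fix $\beta<\beta_1<\beta_2<\phi(W_0)$. For a large integer $L$, put $\Lambda=\Lambda_{2^{-L}}$ and
\[
 m(g,u)=p\{u'\in\Lambda:|\pi_{W_0}g(x_{u'}-x_u)|\le6\cdot2^{-L}\},\qquad u\in\Lambda.
\]
By Jensen's inequality, $-\sum_up_u\log m(g,u)\ge H_L(W_0,g)-O(1)$. Using Lemma~\ref{lem:phi}, fix $L$ so large that this sum is at least $\beta_2L$ for all $g$, and that $\beta_1L\ge\beta(L-\log r_*)$.

Let $J=\lfloor\log(1/r)/(L-\log r_*)\rfloor$. Every $w\in\Lambda_r$ begins with $J$ blocks $u_1,\dots,u_J\in\Lambda$, and $r_{u_1\cdots u_J}\ge r$. Under the weights $p_w$ these blocks are independent. Let $\GG$ consist of the words with
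\[
 \prod_{j=1}^Jm(gO_{u_1\cdots u_{j-1}},u_j)\le2^{-\beta_1LJ}.
\]
The logarithms of the factors are bounded, and their conditional means are at most $-\beta_2L$. By Azuma's inequality, $p(\GG)\ge1-e^{-cJ}\ge1-Cr^c$.

Suppose that $\|\pi_W-\pi_{W_0}\|\le2^{-L}$ and $|\pi_Wgx_w-y|\le r$. Put $v=u_1\cdots u_{j-1}$. Since $r\le r_v2^{-L}$, identity \eqref{eq:zoom} places $\pi_WgO_vx_{u_j}$ in a ball of radius $2\cdot2^{-L}$ that depends only on $v$ and $y$. Let $\mathcal U_v$ be the set of blocks with this property. For $u,u'\in\mathcal U_v$ we have $|\pi_{W_0}gO_v(x_u-x_{u'})|\le6\cdot2^{-L}$. Thus $m(gO_v,u)\ge p(\mathcal U_v)$, and
\[
 \sum_{u\in\mathcal U_v}\frac{p_u}{m(gO_v,u)}\le1.
\]
Summing over $u_J,\dots,u_1$ in turn bounds the left side of \eqref{eq:prune} by $2^{-\beta_1LJ}\le Cr^\beta$.
\end{proof}

\section{Dimensions of projections}\label{sec:dim}

\subsection{A two-scale orthogonality estimate}
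Let $N$ be $G^0$ or $G'$, and let $X_1,\dots,X_n$ be a basis of its Lie algebra. For a subspace $W$ define
\[
 T_W\xi=(\pi_{W^\perp}X_j\xi)_{j=1}^n,\qquad\xi\in W.
\]
This map vanishes exactly when $W$ is $N$-invariant. We consider orthogonal splittings $W=W_1\oplus W_2$ with $W_2\ne\{0\}$ and
\begin{equation}\label{eq:split}
 |T_W\xi|\ge c_0|\xi_2|\quad(\xi\in W),\qquad\text{where }\xi_2=\pi_{W_2}\xi.
\end{equation}
In each dimension fix a smooth radial probability density supported in the unit ball. Let $\psi_R^W$ be its rescaling to the ball of radius $1/R$ in $W$. Given $R\ge2$ and $\eta>0$, define two operators on measures on $W$:
\[
 P\nu=\psi^W_R*\psi^W_R*\nu,\qquad Q\nu=\psi^{W_2}_{R^{1-\eta}}*\nu .
\]
So $P$ smooths at scale $1/R$, while $Q$ smooths at a coarser scale and only along $W_2$.

\begin{lemma}\label{lem:key}
Let $\WW\subset\Gr(d,k)$ be compact, where $1\le k<d$, and let $\alpha\ge0$ and $c_0>0$. Suppose that
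\[
 \phi(W)\ge\alpha,\qquad\phi(W+\R\zeta)>\alpha\qquad(W\in\WW,\ \zeta\notin W).
\]
There are $\eta\in(0,1/10)$ and $C,c>0$, and for each $R\ge2$ a random element $h$ of $N$, with the following property. For every $W\in\WW$, every splitting satisfying \eqref{eq:split} and every $g\in G$,
\[
 P(1-Q)\mu_{W,hg}=E+F,\qquad\|E\|_1\le CR^{-c},\qquad\E\|F\|_2^2\le CR^{k-\alpha-c},
\]
with $F$ supported in $B(0,C)$.
\end{lemma}

\begin{proof}
The family $\WW^+$ of all the spaces $W+\R\zeta$ is compact. By semicontinuity we can choose $\eta$ with $\phi>\alpha+10\eta$ on $\WW^+$. We may assume that $R$ is large. Put
\[
 r=R^{-1/2},\qquad\tau=rR^{-\eta},\qquad X=\tau\sum_jt_jX_j,\qquad h=\exp X,
\]
where the $t_j$ are independent and uniform on $[-1,1]$.

\emph{Pruning.} Let $\GG\subset\Lambda_r$ be pruned at $(g,r)$ for both $(\WW,\alpha-\eta/2)$ and $(\WW^+,\alpha+10\eta)$. For $w\in\GG$, let $\mu_w\le\mu$ be pruned for $(\WW,\alpha-\eta/2)$ at $(gO_w,r)$. Put $\nu_w=\pi_WgS_w\mu_w$ and $f_w=\psi_R^W*\nu_w$. Since $1/R=r^2\le Crr_w$, the measure $\nu_w$ gives mass $O(r^{\alpha-\eta/2})$ to balls of radius $1/R$. Hence
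\begin{equation}\label{eq:fw}
 \|f_w\|_2^2\le\|f_w\|_\infty\le CR^kr^{\alpha-\eta/2}.
\end{equation}
None of these objects depends on $X$.

\emph{Linearisation.} For $x\in S_wA$,
\[
 \pi_Whgx=\pi_Wgx+\pi_WXgx_w+O(\tau r),\qquad\tau r=R^{-1-\eta}.
\]
Let $\nu_w^X$ be the translate of $\nu_w$ by $\pi_WXgx_w$, and define
\[
 F=P(1-Q)\sum_{w\in\GG}p_w\nu_w^X.
\]
The kernel of $P(1-Q)$ has $L^1$ norm at most $2$, and its gradient has $L^1$ norm $O(R)$. The pruned mass is $O(r^c)$. So the remainder $E$ satisfies $\|E\|_1\le C(r^c+R^{-\eta})$.

\emph{Localisation.} Partition $W$ into cubes $D$ of side $r$. Let $\GG_D$ be the set of $w\in\GG$ with $\pi_Wgx_w\in D$, and let $F_D$ be the corresponding part of $F$. It is supported within $O(r)$ of $D$. Therefore $\|F\|_2^2\le C\sum_D\|F_D\|_2^2$. On the Fourier side,
\[
 \widehat{F_D}(\xi)=b(\xi)\sum_{w\in\GG_D}p_w\widehat{f_w}(\xi)e^{-i\langle\xi,Xgx_w\rangle},
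\]
where $b$ is the multiplier of $\nu\mapsto\psi_R^W*(1-Q)\nu$. Thus
\begin{equation}\label{eq:b}
 |b(\xi)|\le2,\qquad|b(\xi)|\le C\frac R{\max\{R,|\xi|\}}\cdot\frac{|\xi_2|}{R^{1-\eta}}.
\end{equation}
Expand the square and take expectations. By the inequality $2|zz'|\le|z|^2+|z'|^2$,
\begin{equation}\label{eq:schur}
 \E|\widehat{F_D}(\xi)|^2\le\sum_{w\in\GG_D}p_w|\widehat{f_w}(\xi)|^2\,\Sigma_w(\xi),
\end{equation}
where, with $z_{w'}=g(x_{w'}-x_w)$,
\[
 \Sigma_w(\xi)=|b(\xi)|^2\sum_{w'\in\GG_D}p_{w'}\prod_j\min\Bigl\{1,\frac1{\tau|\langle X_j\xi,z_{w'}\rangle|}\Bigr\}.
\]

\emph{Orthogonality.} We claim that $\Sigma_w(\xi)\le Cr^{\alpha-\eta/2}R^{-\eta}$ for all $\xi$. Note that $p(\GG_D)\le Cr^{\alpha-\eta/2}$. If $|\xi_2|\le R^{-2\eta}\max\{R,|\xi|\}$, the claim follows from \eqref{eq:b}.

Otherwise $|\xi_2|\ge R^{1-2\eta}$ and $|\xi|\le R^{2\eta}|\xi_2|$. By \eqref{eq:split} there are $j$ and a unit vector $\zeta\in W^\perp$ with $\pi_{W^\perp}X_j\xi=\lambda\zeta$ and $\lambda\ge c|\xi_2|$. Consider first the words $w'\in\GG_D$ with $|\langle\zeta,z_{w'}\rangle|\le R^{4\eta}r$. The projections of their points $gx_{w'}$ to $W+\R\zeta$ lie in $O(R^{4\eta})$ balls of radius $r$. Their total weight is therefore at most
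\[
 CR^{4\eta}r^{\alpha+10\eta}=Cr^\alpha R^{-\eta}.
\]
For the remaining words, $|\pi_Wz_{w'}|\le Cr$ gives
\[
 \tau|\langle X_j\xi,z_{w'}\rangle|\ge\tau|\xi_2|\,(cR^{4\eta}-CR^{2\eta})\,r\ge c'R^\eta.
\]
This proves the claim.

Finally, integrate \eqref{eq:schur} in $\xi$, sum over $D$ and use \eqref{eq:fw}. We get
\[
 \E\|F\|_2^2\le CR^kr^{2\alpha-\eta}R^{-\eta}=CR^{k-\alpha-\eta/2}.\qedhere
\]
\end{proof}

\subsection{Maximal subspaces}
Call $W$ \emph{maximal} if $\phi(W+\R\zeta)>\phi(W)$ for every $\zeta\notin W$.

\begin{proposition}\label{prop:maximal}
Let $W$ be maximal, and let $U$ be the largest $G^0$-invariant subspace of $W$. Then $\phi(W)=\phi(U)+\dim W-\dim U$.
\end{proposition}

\begin{proof}
We use induction on $k=\dim W$, and may assume $W\ne U$. Take $N=G^0$, $W_1=\ker T_W$ and $W_2=W\cap W_1^\perp$. Then $U\subset W_1\ne W$, and \eqref{eq:split} holds for some $c_0>0$. Put $k_i=\dim W_i$, $\alpha=\phi(W)$ and $\alpha_1=\phi(W_1)$. We will show that
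\begin{equation}\label{eq:step}
 \alpha=\alpha_1+k_2.
\end{equation}
This is enough. Indeed, by \eqref{eq:lip}, we then have $\phi(W_1+\R\zeta)\ge\alpha-(k_2-1)>\alpha_1$ for $\zeta\in W\setminus W_1$. For $\zeta\notin W$ we have $\phi(W_1+\R\zeta)\ge\phi(W+\R\zeta)-k_2>\alpha_1$. So $W_1$ is maximal, and the induction hypothesis applies to it.

Suppose that \eqref{eq:step} fails. By \eqref{eq:lip}, $\gamma=\alpha_1+k_2-\alpha$ is positive. Apply Lemma~\ref{lem:key} with $\WW=\{W\}$, and put $\rho=R^{\eta-1}$ and $\varepsilon=\eta\gamma/2$.

We first estimate $PQ\mu_{W,g}$ for an arbitrary $g$. Let $\GG$ be pruned for $(\{W\},\alpha-\varepsilon)$ at $(g,\rho)$. For $w\in\GG$, let $\mu_w$ be pruned for $(\{W_1\},\alpha_1-\varepsilon)$ at $(gO_w,R^{-\eta})$. Then $\mu'=\sum_{w\in\GG}p_wS_w\mu_w\le\mu$ has mass at least $1-CR^{-c}$. The kernel of $PQ$ is at most $CR^{k_1}\rho^{-k_2}$. It is supported in a box of size $O(1/R)$ along $W_1$ and $O(\rho)$ along $W_2$. The measure $\pi_Wg\mu'$ gives every such box mass at most $C\rho^{\alpha-\varepsilon}R^{-\eta(\alpha_1-\varepsilon)}$. Hence
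\[
 \|PQ\pi_Wg\mu'\|_2^2\le\|PQ\pi_Wg\mu'\|_\infty\le CR^{k-\alpha+\varepsilon-\eta\gamma}=CR^{k-\alpha-\varepsilon}.
\]

Use this with $hg$ in place of $g$, and add the decomposition of Lemma~\ref{lem:key}. The probability density $f=P\mu_{W,hg}$ then splits as $E'+F'$, where, for some $c>0$,
\[
 \|E'\|_1\le CR^{-c},\qquad\E\|F'\|_2^2\le CR^{k-\alpha-c}.
\]
Put $M=R^{k-\alpha-c/2}$ and $\delta=\int_{\{f>M\}}f$. On $\{f>M\}$ we have $f\le2|E'|+4|F'|^2/M$, so $\E\delta\le CR^{-c/2}$. Also $f\le CR^k$, whence $\int f\log f\le\log M+C\delta\log R$. By Jensen's inequality on cubes of side $1/R$,
\[
 H_{\log R}(W,hg)\ge k\log R-\int f\log f-C\ge(\alpha+c/2-C\delta)\log R-C.
\]
Average over $h$ and $g\in G$, and let $R\to\infty$. This gives $\phi(W)\ge\alpha+c/2$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:dim}
Suppose that $G$ is connected or that $G^0$ is irreducible. For every $V\in\Gr(d,k)$, the measure $\mu_V$ is exact dimensional of dimension $\phi(V)$, and \eqref{eq:formula} holds.
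\end{corollary}

\begin{proof}
In both cases every $G^0$-invariant subspace is $G$-invariant. Let $s$ be the right side of \eqref{eq:formula}. By \eqref{eq:lip}, $\phi(V)\le s$. Among the subspaces $W\supset V$ with $\phi(W)=\phi(V)$, choose one of largest dimension. It is maximal. With $U$ as in Proposition~\ref{prop:maximal},
\[
 \phi(V)=\phi(U)+\dim W-\dim U\ge\dim\mu_U+\dim(V+U)-\dim U\ge s.
\]

Let $\beta<s$, and let $\mu'$ be pruned for $(\{V\},\beta)$ at $(I,2^{-n})$. For large $C$, a dyadic cube of side $2^{-n}$ with $\mu_V$-mass above $C2^{-n\beta}$ gets at least half of that mass from $\mu-\mu'$. So these cubes have total mass $O(2^{-cn})$. By the Borel--Cantelli lemma, the lower local dimension of $\mu_V$ is at least $s$ almost everywhere.

Now let $U$ attain the minimum and let $\varepsilon>0$. As $\mu_U$ is exact dimensional, there is $Y\subset A$ with $\mu(Y)>1-\varepsilon$ such that $\pi_UY$ has upper box dimension at most $\dim\mu_U+\varepsilon$. The same bound holds for $\pi_{U\cap V}Y$, so $\pi_VY$ has upper box dimension at most $s+\varepsilon$. Hence the upper local dimension of $\mu_V$ is at most $s$ almost everywhere.
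\end{proof}

\section{Smoothing on average over cosets}\label{sec:average}

For $B>0$ put $K_B^W=\Gamma^W_{1/B}-\Gamma^W_{2/B}$ and, following \cite{JS}, let
\[
 \Delta_B(W,g)=\|K_B^W*\mu_{W,g}\|_1.
\]
Since $\|\nabla K_B^W\|_1\le CB$, and by a change of variables in \eqref{eq:zoom},
\begin{equation}\label{eq:Delta}
 \|\Delta_B(W,\cdot)\|_\Lip\le C(1+B),\qquad\|K_B^W*\pi_WgS_w\mu\|_1=\Delta_{Br_w}(W,gO_w).
\end{equation}

Call $W$ \emph{admissible} if it contains no nonzero $G'$-invariant subspace and $\phi(W+\R\zeta)>\dim W$ for all $\zeta\notin W$. Such a space is maximal, so $\phi(W)=\dim W$ by Proposition~\ref{prop:maximal}. It follows from \eqref{eq:lip} that every subspace of an admissible space is admissible.

\begin{proposition}\label{prop:average}
Let $\WW\subset\Gr(d,k)$ be a compact family of admissible subspaces. There are $C,c>0$ such that
\[
 \int_{G'}\Delta_B(W,hg)\dd h\le CB^{-c}\qquad(W\in\WW,\ g\in G,\ B>0).
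\]
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=0$ the integrand vanishes. Let $k\ge1$ and take $N=G'$. The norm $\|T_W\|$ is positive and continuous on $\WW$, so it is at least some $c_0>0$. Let $W_2$ be a line in $W$ on which $T_W$ attains its norm, and put $W_1=W\cap W_2^\perp$. The singular value decomposition gives \eqref{eq:split}.

Apply Lemma~\ref{lem:key} with $\alpha=k$. We may assume that $B$ is large, and we define $R$ by $B=R^{1-\eta/2}$. Regard $K=K_B^W$ as a convolution operator and write
\[
 K=K(1-P)+KP(1-Q)+PKQ.
\]
The kernel of the first term has $L^1$ norm at most $CB/R=CR^{-\eta/2}$. For the second term, Lemma~\ref{lem:key}, the Cauchy--Schwarz inequality and invariance of Haar measure give
\[
 \int_{G'}\|P(1-Q)\mu_{W,hg}\|_1\dd h\le CR^{-c/2}.
\]

For the third term we use
\[
 K_B^W=K_B^{W_1}\otimes\Gamma^{W_2}_{1/B}+\Gamma^{W_1}_{2/B}\otimes K_B^{W_2}.
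\]
Put $\psi=\psi^{W_2}_{R^{1-\eta}}$. Since $K_B^{W_2}$ has mean zero, $\|K_B^{W_2}*\psi\|_1\le CR^{1-\eta}/B=CR^{-\eta/2}$. So for every $g$,
\[
 \|PKQ\mu_{W,g}\|_1\le\|(K_B^{W_1}\otimes\psi)*\mu_{W,g}\|_1+CR^{-\eta/2}.
\]
Decompose $\mu$ over $\Lambda_\rho$ with $\rho=R^{-1+3\eta/4}$. On the cylinder $S_wA$, replace the coordinate $\pi_{W_2}gx$ by the constant $\pi_{W_2}gx_w$. This costs at most $C\rho\|\nabla\psi\|_1\le CR^{-\eta/4}$ in $L^1$, and each cylinder now contributes a tensor product. By \eqref{eq:Delta},
\[
 \|PKQ\mu_{W,g}\|_1\le\sum_{w\in\Lambda_\rho}p_w\Delta_{Br_w}(W_1,gO_w)+CR^{-\eta/4}.
\]
Here $Br_w\ge r_*R^{\eta/4}$. Replace $g$ by $hg$ and integrate over $h\in G'$. The hyperplanes of the members of $\WW$ form a compact family of admissible spaces, so the induction hypothesis bounds the sum by a negative power of $R$.
\end{proof}

\section{Mixing on cosets and absolute continuity}\label{sec:mix}

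This section adapts \cite[Sections~3--5]{JS} to groups that may be disconnected or have a central torus. The walk need not mix on $G$, but it mixes along the cosets of $G'$. We assume that $G'$ is nontrivial, as otherwise no nonzero subspace is admissible.

\subsection{Blocks of fixed type}
The \emph{type} of a word records how often each letter occurs in it. Words of one type $\mathbf c$ have the same weight and the same contraction ratio. For a real function $F$ on $G$, let $M_{\mathbf c}F(g)$ be the mean of $F(gO_u)$ over the words $u$ of type $\mathbf c$. Put
\[
 \overline F(g)=\int_{G'}F(hg)\dd h=\int_{G'}F(gh)\dd h.
\]
As $G'$ is normal, $F\mapsto\overline F$ commutes with every $M_{\mathbf c}$.

\begin{lemma}\label{lem:mix}
There are a type $\mathbf c_*$ and constants $C,c>0$ such that, whenever $\mathbf c_*$ occurs $n_*$ times among $\mathbf c_1,\dots,\mathbf c_n$,
\[
 \|M_{\mathbf c_1}\cdots M_{\mathbf c_n}F\|_\infty\le\|\overline F\|_\infty+Ce^{-cn_*^{1/3}}\|F\|_\Lip.
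\]
\end{lemma}

\begin{proof}
The elements $O_u$ that lie in $G^0$ are dense in $G^0$. Their commutators $O_{uv}^{-1}O_{vu}$ therefore generate a dense subgroup of $G'$. By Theorem~\ref{thm:varju}(a), finitely many of them, say $h_1,\dots,h_q$, already do so. The words $uv$ and $vu$ have the same type, and adding a common prefix to them leaves $O_{uv}^{-1}O_{vu}$ unchanged. So there is a single type $\mathbf c_*$ such that each $h_j$ equals $O_u^{-1}O_v$ for two words of type $\mathbf c_*$. With $u,v$ independent and uniform of this type,
\begin{equation}\label{eq:dirichlet}
 \|F\|_2^2-\|M_{\mathbf c_*}F\|_2^2=\tfrac12\E\|F-F(\,\cdot\,O_u^{-1}O_v)\|_2^2\ge c\sum_j\|F-F(\,\cdot\,h_j)\|_2^2.
\end{equation}

It suffices to treat $F$ with $\overline F=0$ and $\|F\|_\Lip\le1$. The operators $M_{\mathbf c}$ preserve these properties and do not increase the $L^2$ norm. Suppose that $\|F\|_2\ge\varepsilon$. The functions $F_g(h)=F(gh)$ have mean zero on $G'$. If $\|F_g\|_2\ge\|F\|_2/2$, then Theorem~\ref{thm:varju}(b) and the same variance identity give
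\[
 \sum_j\|F_g-F_g(\,\cdot\,h_j)\|_2^2\ge\frac{c\|F_g\|_2^2}{\log^2(2+1/\varepsilon)}.
\]
Such $g$ account for at least three quarters of $\|F\|_2^2=\int_G\|F_g\|_2^2\dd g$. By \eqref{eq:dirichlet}, $M_{\mathbf c_*}$ therefore multiplies the norm of $F$ by at most $1-c/\log^2(2+1/\varepsilon)$.

Hence $F_n=M_{\mathbf c_1}\cdots M_{\mathbf c_n}F$ satisfies
\[
 \|F_n\|_2\le\max\bigl\{\varepsilon,\exp\bigl(-cn_*/\log^2(2+1/\varepsilon)\bigr)\bigr\}.
\]
Take $\varepsilon=\exp(-n_*^{1/3})$. Since $\|F_n\|_\Lip\le1$, integrating over a ball around a maximum of $|F_n|$ gives $\|F_n\|_\infty\le C\|F_n\|_2^{2/(\dim G+2)}$. The lemma follows.
\end{proof}

\subsection{Densities and their tails}

\begin{proposition}\label{prop:ac}
Let $\WW\subset\Gr(d,k)$, $k\ge1$, be a compact family of admissible subspaces. Every $\mu_{W,g}$ with $W\in\WW$ and $g\in G$ has a density $f_{W,g}$, and these densities satisfy \eqref{eq:rates} with common constants.
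\end{proposition}

\begin{proof}
Let $B=2^T$ with $T$ large, and put $a=\gamma T^{1/3}$ for a small constant $\gamma>0$. Read a random sequence of independent letters with law $(p_i)$ in blocks of the length of $\mathbf c_*$. Stop at the first concatenation $w$ of blocks for which $R=Br_w$ is at most $2^a$. Then $R\ge c2^a$, and by \eqref{eq:Delta},
\[
 \Delta_B(W,g)\le\E\,\Delta_R(W,gO_w).
\]
At least $cT$ blocks are read. By Chernoff's bound, at least $c'T$ of them have type $\mathbf c_*$, except with probability $Ce^{-cT}$.

The stopping time and $R$ depend only on the types of the blocks. Given the types, the blocks are independent and uniform within their types. So Lemma~\ref{lem:mix} applies to the conditional expectation. Together with Proposition~\ref{prop:average} and \eqref{eq:Delta}, it gives
\[
 \Delta_B(W,g)\le C2^{-ca}+C2^ae^{-cT^{1/3}}+Ce^{-cT}.
\]
For small $\gamma$ this is at most $Ce^{-c(\log B)^{1/3}}$.

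These bounds are summable over $B=2^j$. Hence $\Gamma^W_{2^{-j}}*\mu_{W,g}$ converges in $L^1$, at the rate stated in \eqref{eq:rates}. It also converges weakly to $\mu_{W,g}$, so the limit is a density $f=f_{W,g}$. For large $M$, take the largest $j$ with $2^{kj}\le M/2$. Then $\Gamma^W_{2^{-j}}*\mu_{W,g}\le M/2$, and so
\[
 \int_{\{f>M\}}f\le2\|f-\Gamma^W_{2^{-j}}*\mu_{W,g}\|_1\le Ce^{-c(\log M)^{1/3}}.\qedhere
\]
\end{proof}

\section{Equivalence and dimension conservation}\label{sec:fibres}

\subsection{Equivalence with Lebesgue measure}
The following argument is that of \cite{Ra20} and \cite[Section~8]{JS}.

\begin{lemma}\label{lem:equiv}
In Proposition~\ref{prop:ac}, $\mu_V$ is equivalent to $\LL_V|_{\pi_VA}$ for each $V\in\WW$, and $\inf_{V\in\WW}\LL_V(\pi_VA)>0$.
\end{lemma}

\begin{proof}
By the tail bound there is $a>0$ such that every set of full $\mu_{V,g}$-measure has Lebesgue measure at least $a$, for all $V\in\WW$ and $g\in G$. This gives the second claim.

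Let $Z\subset\pi_VA$ be a Borel set with $\mu_V(Z)=0$. Since $p_wS_w\mu\le\mu$, the set $\pi_VS_wA\setminus Z$ has full measure for $\pi_VS_w\mu$. By \eqref{eq:zoom}, its Lebesgue measure is at least $ar_w^k$. Each $y\in Z$ satisfies $\pi_VS_wA\subset B(y,2r_w)$ for arbitrarily long words $w$. So $Z$ has no density point, and $\LL_V(Z)=0$.
\end{proof}

\subsection{Conditional measures in the presence of overlaps}

\begin{lemma}\label{lem:fibres}
Let $V\in\Gr(d,k)$, and suppose that $\mu_V$ is exact dimensional. For $\mu$-almost every $x$, the upper local dimension of $\mu_{V,\pi_Vx}$ at $x$ is at most $\dim\mu-\dim\mu_V$. If $V$ is admissible, the lower local dimension is at least $\dim\mu-k$.
\end{lemma}

\begin{proof}
Use dyadic cubes adapted to $V\oplus V^\perp$. Let $D_n(x)$ be the cube of side $2^{-n}$ that contains $x$, and put $q(D)=\mu(D)/\mu_V(\pi_VD)$. For $\mu_V$-almost every $y$, the numbers $q(D)$ sum to one over the cubes of side $2^{-n}$ that meet $\pi_V^{-1}\{y\}$. Hence
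\[
 \mu\{x:\mu_{V,\pi_Vx}(D_n(x))<n^{-2}q(D_n(x))\}\le n^{-2}.
\]
The Borel--Cantelli lemma gives the first claim.

Now let $V$ be admissible, and let $D$ have side $2^{-n}$. If $f_D$ is the density of $\pi_V(\mu|_D)$, then $\mu_{V,y}(D)=f_D(y)/f_V(y)$ for $\mu_V$-almost every $y$. We have
\[
 \mu|_D\le\sum\{p_wS_w\mu:w\in\Lambda_{2^{-n}},\ S_wA\cap D\ne\varnothing\}.
\]
Let $m_D$ be the mass of the right side. Then $\sum_Dm_D\le C$, and $m_D\le\mu(B(x,C2^{-n}))$ for $x\in D$.

Fix $\varepsilon>0$ and put $M=2^{\varepsilon n}$ and $\lambda_D=Mr_*^{-k}2^{nk}m_D$. Each $\pi_VS_w\mu$ in the sum is a copy of $\mu_{V,O_w}$ scaled by $r_w\ge r_*2^{-n}$. Since the positive part is subadditive,
\[
 \int(f_D-\lambda_D)^+\le m_D\sup_g\int(f_{V,g}-M)^+\le Cm_De^{-c(\varepsilon n)^{1/3}}.
\]
The $\mu$-measure of $\{x\in D:f_D(\pi_Vx)>2\lambda_D\}$ is at most twice the left side. These bounds are summable over $D$ and $n$. So for almost every $x$ and all large $n$,
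\[
 \mu_{V,\pi_Vx}(D_n(x))\le\frac{C2^{(k+\varepsilon)n}\mu(B(x,C2^{-n}))}{f_V(\pi_Vx)}.
\]
As $\mu$ is exact dimensional and $\varepsilon$ is arbitrary, the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)} and \textup{(ii)}]
The only $G^0$-invariant subspaces are $\{0\}$ and $\R^d$. Corollary~\ref{cor:dim} thus gives $\dim\mu_W=\phi(W)=\min\{\dim W,\dim\mu\}$ for every $W$. If $\dim\mu\le k$, the first part of Lemma~\ref{lem:fibres} completes the proof of (i).

Let $\dim\mu>k$. We check that no $k$-plane contains a nonzero $G'$-invariant subspace $U$. This is clear if $G^0$ is semisimple, for then $G'=G^0$. Otherwise, by Schur's lemma, the centre of the Lie algebra of $G$ restricted to $G^0$ is spanned by a complex structure $J$. Then $U+JU$ is $G^0$-invariant, and $\dim U\ge d/2>k$.

Also $\phi(V+\R\zeta)=\min\{k+1,\dim\mu\}>k$ for $\zeta\notin V$. So every $V\in\Gr(d,k)$ is admissible. Apply Proposition~\ref{prop:ac} with $\WW=\Gr(d,k)$, and then Lemmas~\ref{lem:equiv} and~\ref{lem:fibres}.
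\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The first part is Corollary~\ref{cor:dim}. For the second, apply \eqref{eq:formula} to $V+\R\zeta$, where $\zeta\notin V$. The term $U=\{0\}$ equals $k+1$. Every other term is at least $\dim\mu_U+k-\dim(U\cap V)$, which exceeds $k$ by \eqref{eq:super}. So $V$ is admissible, and we conclude as above with $\WW=\{V\}$.
\end{proof}

\section{The critical dimension}\label{sec:critical}

Put $\theta(x)=\limsup_{r\to0}r^{-k}\mu(B(x,r))$. We first show that $\theta$ cannot vanish when $\dim\mu\le k$. The idea is that of Kesten's theorem \cite{Ke} that a divergent sum of a stationary sequence grows linearly. Below, $\Pi$ is the coding map, $\sigma$ is the shift and $\Pp$ is the Bernoulli measure, so that $\mu=\Pi\Pp$.

\begin{lemma}\label{lem:density}
If $\dim\mu\le k$, then $\theta>0$ almost everywhere with respect to $\mu$.
\end{lemma}

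\begin{proof}
We have $\theta(S_ix)\ge p_ir_i^{-k}\theta(x)$. By ergodicity of the shift, $\mu\{\theta>0\}$ is $0$ or $1$. Suppose that it is $0$. Given $\delta>0$, choose $r_0\in(0,1)$ and a Borel set $E$ with $\mu(E)>1/2$ such that
\[
 \mu(B(x,r))\le\delta r^k\qquad(x\in E,\ r\le6r_0).
\]
In this proof we code $\mu$ with the alphabet $\Lambda=\Lambda_{r_0}$.

For $z\in\R^d$, let $\mathcal A_m(z)$ be the set of $v\in\Lambda^m$ such that $S_vA$ meets $E$ and $|x_v-z|\le2r_v$. The ratios $r_v$ lie in $O(m)$ intervals $(\rho/2,\rho]$ with $\rho\le r_0$. The cylinders belonging to one interval lie in a ball of radius $6\rho$ centred in $E$. Therefore
\begin{equation}\label{eq:block}
 \sum_{v\in\mathcal A_m(z)}p_vr_v^{-k}\le C_1\delta\,2^m,\qquad C_1=C_1(k,r_*).
\end{equation}
Take $\delta=1/(64C_1)$.

Let $\Omega_0$ be the set of sequences $\omega$ with $\Pi\omega\in E$ such that, for every $J\ge J_0$, at least half of the indices $0\le j<J$ satisfy $\Pi\sigma^j\omega\in E$. By the ergodic theorem, $\Pp(\Omega_0)>0$ for large $J_0$.

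Let $r$ be small, and let $\omega\in\Omega_0$ satisfy $|\Pi\omega-z|\le r$. Let $J$ be the largest integer with $r_{\omega|J}\ge r$. Then $r_{\omega|J}\le Cr$ and $J\ge c\log(1/r)$. Cut $\omega|J$ at the indices $j$ with $\Pi\sigma^j\omega\in E$. This gives words $v_1,\dots,v_n$ of lengths $m_1,\dots,m_n$, with $n\ge J/2$ and
\[
 v_i\in\mathcal A_{m_i}\bigl(S_{v_1\cdots v_{i-1}}^{-1}z\bigr).
\]
For given $J$ there are at most $2^J$ choices of the lengths. For each choice, \eqref{eq:block} bounds the sum of $p_vr_v^{-k}$ over the possible words $v=\omega|J$ by $64^{-J/2}2^J$. Hence
\[
 \Pp\bigl(\Omega_0\cap\Pi^{-1}B(z,r)\bigr)\le Cr^k\sum_{J\ge c\log(1/r)}2^{-J}\le Cr^{k+c}.
\]
So $\mu$ dominates a nonzero measure with Frostman exponent $k+c$. This contradicts $\dim\mu\le k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
The case $\dim\mu<k$ follows from (i). Let $\dim\mu=k$. We first check that, for unit vectors $z$ and $0<\delta\le1$,
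\begin{equation}\label{eq:cone}
 \int_G\mathbf 1\{|\pi_Vgz|\le\delta\}\dd g\ge c\delta^k.
\end{equation}
If $G$ is transitive on the sphere, then $gz$ is uniformly distributed and this is clear. If $V=\R\xi$ with $|\xi|=1$, consider $F(g)=\langle\xi,gz\rangle$ on $G^0$. By irreducibility it has mean $0$ and mean square $1/d$, and $|F|\le1$. So each of the sets $\{\pm F\ge1/(4d)\}$ has measure at least $1/(4d)$. For $\delta\le1/(4d)$, apply the $L^1$ Poincar\'e inequality on $G^0$ to the truncation of $F$ at $\pm\delta$. It gives $c\delta\le\int_{\{|F|\le\delta\}}|\nabla F|$. As $|\nabla F|\le C$, we get \eqref{eq:cone}.

Suppose that $\mu_V$ is not singular. By Lemma~\ref{lem:density} there is a Borel set $E$ of positive measure on which $\theta\ge c$ and such that $\nu=\mu|_E$ satisfies $\pi_V\nu\le C\LL_V$. The last bound gives $\nu(B(x,r))\le Cr^k$. By the density theorem for Hausdorff measure \cite[Theorem~6.9]{Mattila},
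\[
 c\,\HH^k|_E\le\nu\le C\,\HH^k|_E.
\]
In particular $\pi_V(\HH^k|_E)\le C\LL_V$. This inequality is invariant under scaling, so $\pi_VO_w(\HH^k|_{S_w^{-1}E})\le C\LL_V$ for every word $w$, with the same constant. Hence
\[
 \pi_VO_w\bigl(\nu|_{S_w^{-1}E}\bigr)\le C\LL_V.
\]

By martingale convergence, $\mu(S_{\omega|n}^{-1}E)\to1$ for almost every $\omega\in\Pi^{-1}E$. Almost surely, the walk $O_{\omega|n}$ also accumulates at every point of $G$. Taking weak limits, we obtain $\pi_Vg\nu\le C\LL_V$ for all $g\in G$. Thus
\[
 (\nu\times\nu)\{(x,x'):|\pi_Vg(x-x')|\le\delta\}\le C\delta^k.
\]
Integrate over $g$, use \eqref{eq:cone} on the pairs with $|x-x'|\ge\delta$, and let $\delta\to0$. As $\nu$ has no atoms, this gives $\iint|x-x'|^{-k}\dd\nu\dd\nu<\infty$. Consequently $\nu(B(x,r))=o(r^k)$ for $\nu$-almost every $x$. But $\nu(B(x,r))/\mu(B(x,r))\to1$ almost everywhere on $E$, which contradicts $\theta\ge c$.
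\end{proof}

\section{Self-similar sets}\label{sec:sets}

\subsection{Measures of full support and large dimension}

\begin{proof}[Proof of Theorem~\ref{thm:sets}]
Put $s=\dimH A$ and let $0<3\varepsilon<s-k$. For small $r$ there are at least $r^{-s+\varepsilon}$ words $w\in\Lambda_r$ whose points $x_w$ are $3r$-separated. The maps $S_w$ form a strongly separated system. If $r$ is small enough, its uniform self-similar measure $\mu^0$ has dimension greater than $s-2\varepsilon$.

Add the original maps to this system, with total weight $\delta>0$. The new IFS has attractor $A$ and group $G$, and its measure $\mu^\delta$ tends weakly to $\mu^0$ as $\delta\to0$. Apply \eqref{eq:lea} with $W=\R^d$, noting that $C_0$ does not depend on the weights. Choosing first $L$ large and then $\delta$ small gives $\dim\mu^\delta>s-3\varepsilon$.

Lemma~\ref{lem:equiv}, applied to $\mu^\delta$, bounds the volumes of the projections from below. By Theorem~\ref{thm:main}(i) and (ii), the fibre of $A$ over $\LL_V$-almost every $y\in\pi_VA$ carries a measure of dimension greater than $s-k-3\varepsilon$. Let $\varepsilon\to0$ along a sequence. The opposite inequality holds for almost every $y$ by \cite[Theorem~7.7]{Mattila}.
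\end{proof}

\subsection{The planar example}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
Identify $\R^2$ with $\mathbb C$. For a large integer $n$, put $\beta=n+i$ and $\mathcal D=\Z[i]\cap B(0,n/10)$. Let $A$ be the attractor of the maps $z\mapsto(z+a)/\beta$, $a\in\mathcal D$. Then $A\subset B(0,1/8)$, so strong separation holds, and $\dimH A=\log\#\mathcal D/\log|\beta|$ tends to $2$ as $n\to\infty$. The only roots of unity in $\mathbb Q(i)$ are $\pm1$ and $\pm i$. So $\beta/\bar\beta$ is not one, and $G=\SO(2)$.

For each $j\ge1$ we have $\beta^jA\subset\Z[i]+A$. If $|u|=1$ and $|u-\beta^j/|\beta|^j|<|\beta|^{-j}$, it follows that
\[
 |\beta|^j\operatorname{Re}(uA)\subset\Z+[-\tfrac14,\tfrac14].
\]
The set of $u$ satisfying this hypothesis for infinitely many $j$ is a dense $G_\delta$ in the circle. For such $u$, the projection $\operatorname{Re}(uA)$ has no Lebesgue density point, so it has zero length.
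\end{proof}

\section{Prospects and open questions}\label{sec:open}

\emph{The remaining cases.}
We have not decided the case $\dim\mu=k\ge2$ when $G$ is not transitive on the sphere. Transitivity is used only for \eqref{eq:cone}, which can fail for small groups, and we expect the projections to be singular there too. Our absolute continuity results also leave out planes that contain a $G'$-invariant subspace. This case includes the question of whether $\mu$ itself is absolutely continuous.

\emph{Regularity of the densities.}
The exponent $1/3$ in \eqref{eq:rates} is that of \cite{JS}, and it comes only from Theorem~\ref{thm:varju}(b). Suppose that the elements $h_j$ in Lemma~\ref{lem:mix} have a spectral gap on $G'$, of any size. Then $n_*^{1/3}$ can be replaced by $n_*$, and taking $a=\gamma T$ in Proposition~\ref{prop:ac} gives $\Delta_B\le CB^{-c}$. The densities are then bounded in $L^q$ for some $q>1$. We do not know whether this holds without a gap, nor whether the sets $\pi_VA$ in Theorem~\ref{thm:sets} have interior points.

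\end{document}
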